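\documentclass[10pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\id}{\mathrm{id}}
\newcommand{\jet}{\operatorname{jet}}
\begin{document}

\begin{flushleft}
{\Large\textbf{Geometric Mixing without Islands: A Bernoulli Loop for the Journal Bearing}}
\end{flushleft}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section*{Abstract}

Walls that go through a cycle and return to their starting position can stir a fluid that has no inertia. Simulations of this geometric mixing show chaos, but they also show unmixed islands, and they leave open whether any cycle mixes all of the fluid. We prove that one does. For Stokes flow between eccentric cylinders, with any radii and any eccentricity outside a discrete set, there is a closed loop of the two cylinder angles, of arbitrarily small amplitude, whose cycle map is Bernoulli on the whole annulus. Repeating this one loop mixes every passive scalar, with no randomness and no diffusion. We also identify the maps that loops can approximate: they are restricted only by the conditions at the walls and by three integral constraints.

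\section*{Introduction}

Can one small cycle of the walls, repeated indefinitely, mix all of a very viscous fluid? A cycle that retraces its path cannot, because Stokes flow is reversible. A cycle that encloses area in the space of wall positions may leave the fluid displaced, by the same geometric phase that propels microscopic swimmers \cite{SW}. Arrieta, Cartwright, Gouillart, Piro, Piro and Tuval \cite{Arrieta} proposed this as a mixing mechanism and named it geometric mixing; see also the review \cite{Frontiers}. Their main model is the journal bearing, driven around a square loop in the two cylinder angles. Their computed Poincar\'e maps are nearly integrable for small squares. For rotations of one or two full turns they show a large chaotic region together with islands.

The journal bearing is one of the oldest examples of chaotic advection \cite{AB,Chaiken}, yet we know of no proof that any periodic protocol, contractible or not, mixes it completely. Separatrix methods \cite{KW} and topological methods \cite{BAS} detect chaos but do not exclude islands. Mixing has been proved for idealized linked twist maps \cite{SOW}, for piecewise linear shears \cite{ELM} and for randomized smooth flows \cite{BCZG}. Control theory gives approximate results. Glass and Horsin \cite{GH} transport fluid regions in Stokes flow using general boundary data. Berger and Turaev \cite{BT} and Agrachev and Kazandjian \cite{AK} approximate conservative maps by flows drawn from special families. Hu \cite{Hu} mixes to any given tolerance by switching between two specially constructed fields, with a protocol that depends on the tolerance.

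Here we prove exact mixing by a fixed periodic protocol, for the true Stokes flow with no-slip walls. We first determine the closure of the group of all cycle maps. We then construct in that closure a Bernoulli map which stays Bernoulli under small perturbations satisfying ten equations, and we solve those equations exactly with a loop. The model map adapts Katok's slow-down construction \cite{Katok,GK}. The idea that such a map survives perturbations with prescribed jets is due to Gerber \cite{Gerber} and to Lewowicz and Lima de S\'a \cite{LL}, who used it to obtain analytic examples. The new ingredients are the density theorem, which holds up to the walls, and a form of this stability suited to no-slip walls.

\section*{Results}

\subsection*{Journal bearing flow}

The fluid fills the closed region $A$ between an outer circle of radius $R_1$ (wall 1) and an inner circle of radius $R_2$ (wall 2). Their centres are a distance $\varepsilon\in(0,R_1-R_2)$ apart. We write $A^\circ$ for the interior. For a function $h$ let $X_h=(-h_y,h_x)$, let $\Phi_h^t$ be the flow of $X_h$, and let $\{h,g\}=X_hg$. Let $\psi_j$ be the stream function of the Stokes flow in which wall $j$ turns about its centre at unit angular velocity while the other wall rests. Turning wall $j$ through an angle $t$, at any speed, moves the fluid by $\Phi_{\psi_j}^t$.

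A \emph{path} is a finite sequence of such turns. We draw it as a polygon starting at the origin of the plane of angles $(\theta_1,\theta_2)$. A \emph{loop} is a path that ends at the origin, so it is contractible in the sense of \cite{Arrieta}. The composition of its flows is its \emph{cycle map}, an analytic area-preserving diffeomorphism that fixes every point of the walls. The cycle maps of loops in the square $|\theta_1|,|\theta_2|<\delta$ form a group $\cH_\delta$.

A point at which both flows stagnate could never be moved. We call $\varepsilon$ \emph{regular} if $A^\circ$ has no such point.

\begin{proposition}\label{P:reg}
For any $R_1>R_2>0$, the eccentricities that are not regular form a discrete subset of $(0,R_1-R_2)$ that is bounded away from $0$. The device simulated in \cite{Arrieta}, with $R_1=1$, $R_2=0.3$ and $\varepsilon=0.4$, is regular.
\end{proposition}

\begin{theorem}\label{T:main}
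Let $\varepsilon$ be regular and $\delta>0$. There is a cycle map $G\in\cH_\delta$ that has a positive Lyapunov exponent almost everywhere and is Bernoulli with respect to normalized area on $A$.
\end{theorem}

Bernoulli means measurably isomorphic to a shift on independent, identically distributed symbols. In particular, every invariant set has zero or full area, so there are no islands. Also, for every concentration $\chi\in L^2(A)$, the field $\chi\circ G^{-n}$ after $n$ cycles converges weakly to the mean of $\chi$. By compact embedding, it converges strongly in the mix-norm of $H^1(A)'$.

\subsection*{The holonomy group}

Near wall $j$ we use the polar angle $s$ about its centre, measured from the line of centres, and $I=|r^2-R_j^2|/2$, where $r$ is the polar radius. The area element is $ds\,dI$. Let $\cL$ be the space of $h\in C^\infty(A)$ such that
\begin{equation}\label{E:L}
h=b_j(s)I^2+O(I^3)\ \text{at wall } j,\qquad
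\int b_1\,ds=\int b_2\,ds=\int_Ah=0 .
\end{equation}
The expansion says that $h$ and $X_h$ vanish on the walls. The integrals say that there is no mean shear on either wall and no Calabi invariant. Let $\cG$ be the group generated by the time-one maps of smooth time-dependent Hamiltonians $h_t\in\cL$.

\begin{theorem}\label{T:dense}
Let $\varepsilon$ be regular and $\delta>0$. Then $\cH_\delta$ is a $C^\infty$-dense subgroup of $\cG$. Moreover, for every $h$ in a dense subspace $V\subset\cL$ there is a smooth family $G_t\in\cH_\delta$, defined for small $|t|$, with $G_0=\id$ and $\partial_tG_t|_{t=0}=X_h$.
\end{theorem}

Thus two rigid rotations of arbitrarily small amplitude approximate every motion that \eqref{E:L} allows, with all derivatives and up to the walls.

\subsection*{Bernoulli mixing}

Approximation alone does not give Theorem~\ref{T:main}, because a small perturbation of a mixing map can have islands. The next result supplies a target for which they can be avoided.

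\begin{theorem}\label{T:model}
There are $f\in\cG$ and distinct points $p_1,p_2\in A^\circ$, with $f(p_i)=p_i$ and $Df(p_i)=\id$, that have the following property. Let $G$ be a smooth area-preserving diffeomorphism of $A$, sufficiently $C^3$-close to $f$, that fixes the walls pointwise and satisfies
\begin{equation}\label{E:jet}
G(p_i)=p_i,\qquad DG(p_i)=\id\qquad(i=1,2).
\end{equation}
Then $G$ has a positive Lyapunov exponent almost everywhere and is Bernoulli.
\end{theorem}

Proposition~\ref{P:reg} and Theorems~\ref{T:dense} and~\ref{T:model} are proved in the Supporting Information.

\begin{proof}[Proof of Theorem~\ref{T:main}]
Put $\jet G=(G(p_i),DG(p_i))_{i=1,2}$. For area-preserving $G$ this lies in the ten-dimensional manifold $(A^\circ\times SL_2(\R))^2$. The first and second derivatives of a function in $\cL$ at $p_1$ and $p_2$ can be prescribed freely. Since $V$ is dense, it contains ten functions for which these data are linearly independent. Let $G^1_t,\dots,G^{10}_t$ be their families from Theorem~\ref{T:dense}, and set $K_\tau=G^1_{\tau_1}\circ\dots\circ G^{10}_{\tau_{10}}\in\cH_\delta$. Then $\tau\mapsto\jet K_\tau$ is a local diffeomorphism at $\tau=0$.

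Choose $G_n\in\cH_\delta$ converging to $f$ in $C^\infty$. Then $\jet G_n^{-1}\to\jet\id$, so for large $n$ we can solve $\jet K_{\tau(n)}=\jet G_n^{-1}$ with $\tau(n)\to0$. The cycle maps $G_n\circ K_{\tau(n)}$ satisfy \eqref{E:jet} and converge to $f$. Theorem~\ref{T:model} applies to them for large $n$.
\end{proof}

\section*{Discussion}

The mechanism proposed in \cite{Arrieta} can therefore mix the journal bearing completely. Neither the islands seen for square loops nor the weak stirring seen for small squares is forced by the constraint that the walls return after a small excursion. Both come from the choice of loop.

The result has limits. The loop has finitely many sides, but the proof gives no bound on their number, and a loop of small amplitude may be very long. The loop is tuned to satisfy \eqref{E:jet}, and we do not claim that all nearby loops mix. We obtain no mixing rate. An exponential rate is impossible: every cycle map satisfies $I\circ G=I+O(I^2)$, so a wall layer of thickness of order $1/n$ stays near the wall for $n$ cycles, as in the experiments of Gouillart et al.\ \cite{Gouillart}. The exceptional eccentricities and the peristaltic model of \cite{Arrieta} are not covered.

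\section*{Supporting Information}

\subsection*{Journal bearing flow}

\paragraph*{Exact solution.}
We put the classical solution \cite{BR} in a convenient form. Let $z=x+iy$ and $\xi=\log|(z+1)/(z-1)|$. After a similarity, $A=\{\xi_1\le\xi\le\xi_2\}$, where $0<\xi_1<\xi_2$ and
\[
\cosh\xi_1=\frac{R_1^2-R_2^2+\varepsilon^2}{2\varepsilon R_1},\qquad
\cosh\xi_2=\frac{R_1^2-R_2^2-\varepsilon^2}{2\varepsilon R_2}.
\]
We have $|\nabla\xi|=\sinh\xi/x$ and $x\coth\xi=(|z|^2+1)/2$. On wall $j$ we have $x=(\cosh\xi_j+\cos s)/\sinh\xi_j$. With $d=\xi_2-\xi_1$, define
\begin{gather*}
W=\beta_0+\beta_1\xi-\coth\xi,\qquad S=\sinh(\xi-\xi_1)\sinh(\xi_2-\xi),\\
P=\tfrac12\sinh(2\xi-\xi_1-\xi_2)-\xi\cosh d ,
\end{gather*}
where $\beta_0,\beta_1$ are fixed by $W(\xi_1)=W(\xi_2)=0$. Then $\beta_1=-\sinh d/(d\sinh\xi_1\sinh\xi_2)<0$. The function $W$ is strictly concave, hence positive in $A^\circ$, and $P'=-2S$. Set
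\begin{align*}
\psi_a&=xW=x(\beta_0+\beta_1\xi)-\tfrac12(|z|^2+1),\\
\psi_b&=xS+P=\Bigl(\frac x2-\xi\Bigr)\cosh d
-\frac{e^{-\xi_1-\xi_2}}4\operatorname{Re}\frac{|z+1|^2}{z-1}
-\frac{e^{\xi_1+\xi_2}}4\operatorname{Re}\frac{|z-1|^2}{z+1}.
\end{align*}
The Laplacian of each is the real part of a rational function of $z$ with no pole in $A$. So each is a Stokes stream function with single-valued pressure. Each is constant on the walls. On wall $j$ their normal derivatives are the constants $W'(\xi_j)\sinh\xi_j$ and $S'(\xi_j)\sinh\xi_j$, so the walls turn rigidly. The two flows are independent. By uniqueness for the Stokes problem, $\psi_a,\psi_b$ and $\psi_1,\psi_2$ have the same span modulo constants.

\begin{lemma}\label{L:shear}
Let $\{i,j\}=\{1,2\}$. At wall $j$ we have $\psi_i=\mathrm{const}+a_j(s)I^2+O(I^3)$, and no Fourier coefficient of $a_j$ vanishes.
\end{lemma}

\begin{proof}
Put $\Delta=\xi_i-\xi_j$ and $D=\Delta\sinh\xi_i-\sinh\xi_j\sinh\Delta$. Then
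\[
S'(\xi_j)=\sinh\Delta,\qquad W'(\xi_j)=\frac{D}{\Delta\sinh^2\xi_j\sinh\xi_i}.
\]
By concavity $W'(\xi_j)$ has the sign of $\Delta$, so $D>0$. Up to a nonzero factor and a constant, $\psi_i=xZ+P$, where $Z=S-WS'(\xi_j)/W'(\xi_j)$. The functions $Z$, $Z'$ and $P'$ vanish at $\xi_j$, and
\[
P''(\xi_j)=-2\sinh\Delta,\qquad
Z''(\xi_j)=-2\cosh\Delta+\frac{2\Delta\sinh\Delta\,\sinh\xi_i\coth\xi_j}{D}.
\]
Since $|\nabla\xi|=\sinh\xi/x$, the function $a_j$ is a nonzero multiple of $Z''(\xi_j)/x+P''(\xi_j)/x^2$. The Poisson kernel and its derivative in $\xi_j$ give, on the wall,
\[
\frac1x=\sum_k(-e^{-\xi_j})^{|k|}e^{iks},\qquad
\frac1{x^2}=\sum_k(\coth\xi_j+|k|)(-e^{-\xi_j})^{|k|}e^{iks}.
\]
Using $\sinh\xi_i=\sinh(\xi_j+\Delta)$, the $k$th coefficient of $Z''/x+P''/x^2$ simplifies to
\[
-2(-e^{-\xi_j})^{|k|}\Bigl[\frac{\sinh\xi_i}{D}(\Delta\cosh\Delta-\sinh\Delta)+|k|\sinh\Delta\Bigr].
\]
The first term in the bracket has the sign of $\Delta$. So does the second when $k\ne0$.
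\end{proof}

\begin{lemma}\label{L:arc}
There is no arc in $A^\circ$ on which $\psi_1$ and $\psi_2$ are both constant.
\end{lemma}

\begin{proof}
On such an arc $\psi_a=c_a>0$ and $\psi_b=c_b$. The coordinate $\xi$ is not constant there, since otherwise $x=c_a/W$ would be constant too. Eliminating $x$ gives $c_aS=(c_b-P)W$ on an interval of $\xi$, hence for all $\xi>0$ by analyticity. As $\xi\to\infty$, the left side has order $e^{2\xi}$ and the right side has order $\xi e^{2\xi}$. This is a contradiction.
\end{proof}

\paragraph*{Proof of Proposition~\ref{P:reg}.}
Since $W>0$, the derivative of $\psi_a$ along a circle $\xi=\mathrm{const}$ vanishes only on the axis $y=0$. The axis meets $A$ in the two segments $x=x_+=\coth(\xi/2)$ and $x=x_-=\tanh(\xi/2)$. On both,
\[
\partial_x^2\psi_a=\frac{4\beta_1}{(x^2-1)^2}-1<0,
\]
and $\psi_a$ vanishes at their ends. So $\psi_a$ has exactly one critical point on each segment, and it depends analytically on $\varepsilon$. Hence $\varepsilon$ fails to be regular exactly when one of two analytic functions of $\varepsilon$ vanishes, namely the values of $\partial_x\psi_b$ at these points.

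The flow $X_{\psi_1+\psi_2}$ differs from rigid rotation about the centre of wall 1 by a Stokes flow with boundary data of size $O(\varepsilon)$. For small $\varepsilon$ it therefore has no zero. So neither analytic function vanishes near $\varepsilon=0$, which proves the first claim.

On the two segments, direct differentiation gives
\begin{gather*}
\partial_x\psi_a=N_\pm:=\beta_0+\beta_1(\xi\mp\sinh\xi)-x_\pm,\qquad
\frac{d\psi_b}{d\xi}=x_\pm S\,E_\pm,\\
E_\pm=\coth(\xi-\xi_1)-\coth(\xi_2-\xi)-2\coth\xi\pm\frac1{\sinh\xi}.
\end{gather*}
By the concavity above, $N_+$ increases with $\xi$ and $N_-$ decreases. Also $E_-<E_+$, and $E_+$ decreases because $\sinh(\xi-\xi_1)<\sinh\xi$ and $\cosh\xi>1$. For the device of \cite{Arrieta}, $\cosh\xi_1=1.3375$ and $\cosh\xi_2=3.125$. To five decimals,
\[
\xi_1=0.80007,\quad \xi_2=1.80594,\quad \beta_0=1.86406,\quad \beta_1=-0.44772 .
\]
Substituting $\xi=1.11$ gives $N_+<-0.01$, $N_->0.25$ and $E_+<-0.07$. Both critical points of $\psi_a$ thus have $\xi>1.11$, where $E_\pm<0$. \qed

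\subsection*{The holonomy group}

From now on $\varepsilon$ is regular. Let $L_0$ be the span of the iterated brackets of $\psi_1,\psi_2$ of length at least two. Let $L$ be its closure in $C^\infty(A)$, and let $L_1$ be the span of $\{L_0,L_0\}$. Let $\Gamma$ be the group generated by the flows of the functions in $\mathfrak g=\R\psi_1+\R\psi_2+L_0$. The main task is to prove that $L=\cL$.

The space $L$ is invariant under composition with $\Gamma$. Indeed, let $T$ be a continuous functional on $C^\infty(A)$ that annihilates $L$, and let $h\in\mathfrak g$ and $g\in L_0$. Then $t\mapsto T(g\circ\Phi_h^t)$ is analytic, and its derivatives $T(X_h^ng)$ at $0$ all vanish. Invariance follows from the Hahn--Banach theorem.

\paragraph*{The walls.}
At wall $j$ we have $\psi_j=\mathrm{const}\pm I+O(I^2)$. Brackets of leading terms obey
\begin{equation}\label{E:br}
\{aI^l,bI^m\}=\pm(m\,a'b-l\,ab')\,I^{l+m-1}.
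\end{equation}
So, at wall $j$, bracketing with $\psi_j$ differentiates the leading coefficient, up to sign. Bracketing with the other stream function raises the order of vanishing. Brackets of functions that are constant on each wall have integral zero. Together these facts give $L\subset\cL$, and show that elements of $L_1$ are $O(I^3)$ at both walls.

\begin{lemma}\label{L:wall}
Fix a wall $j$ and integers $m,M\ge2$. Consider the $h\in L_0$ that equal $b(s)I^m+O(I^{m+1})$ at wall $j$ and are $O(I^M)$ at the other wall. For $m=2$ their coefficients $b$ are $C^\infty$-dense among functions of mean zero. For $m\ge3$ they are dense among all functions, even if $h$ is required to lie in $L_1$.
\end{lemma}

\begin{proof}
Let $i$ be the other wall. For $n\ge M$ the function $X_{\psi_j}^n\psi_i$ is $O(I^M)$ at wall $i$. At wall $j$ its $I^2$ coefficient is $\pm a_j^{(n)}$. A distribution on the circle that annihilates all these derivatives annihilates every translate of $a_j^{(M)}$, by analyticity. By Lemma~\ref{L:shear} it is constant. This proves the case $m=2$.

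By \eqref{E:br}, the bracket of $e^{ils}I^2$ and $e^{iks}I^m$ is $\pm i(ml-2k)e^{i(l+k)s}I^{m+1}$. Every integer can be written as $l+k$ with $l$, $k$ and $ml-2k$ nonzero. Induction on $m$ finishes the proof.
\end{proof}

We also need one steady flow with twist. Take $\psi=\psi_1+\mu\psi_2$, with $\mu\neq0$ chosen so that its $I^2$ coefficient at wall 1 has nonzero mean $\bar a$. This is possible by Lemma~\ref{L:shear}. Both walls turn, so each has a collar of closed streamlines. There we have smooth action-angle coordinates $J=I+O(I^2)$ and $\vartheta=s+O(I)$, in which the flow is $\dot\vartheta=\omega(J)$. The frequencies at the two walls are $\pm1$ and $\pm\mu$. The action $J$ is the mean of $I$ over a streamline, so at wall 1 we have $\psi=\mathrm{const}\pm J+\bar aJ^2+O(J^3)$. Hence $\omega'\ne0$ near wall 1.

\paragraph*{One and two particles.}

\begin{lemma}\label{L:one}
$\Gamma$ is transitive on $A^\circ$. At each $p\in A^\circ$ the differentials of the functions in $L_1$ span the cotangent plane.
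\end{lemma}

\begin{proof}
By regularity, $d\psi_j(p)\neq0$ for some $j$. Suppose that $dg(p)$ is parallel to $d\psi_j(p)$ for all $g\in\mathfrak g$. Then $X_{\psi_j}^n\psi_i(p)=0$ for all $n\ge1$ and $i=1,2$. By analyticity both stream functions are constant along the streamline of $\psi_j$ through $p$, contrary to Lemma~\ref{L:arc}. So the fields of $\mathfrak g$ span every tangent plane. The orbits of $\Gamma$ in $A^\circ$ are then open, and there is only one.

The closure of $L_1$ is $\Gamma$-invariant, so the rank of its differentials is constant on $A^\circ$. If the rank were at most one, any two elements of $L_1$ would have zero bracket. But Lemma~\ref{L:wall} gives two elements with leading terms close to $I^3\cos s$ and $I^3\sin s$, whose bracket is nonzero by \eqref{E:br}.
\end{proof}

\begin{lemma}\label{L:two}
For distinct $p,q\in A^\circ$, the map $h\mapsto(dh(p),dh(q))$ from $L$ to $\R^4$ is onto.
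\end{lemma}

\begin{proof}
Otherwise there is a pair of tangent vectors $(v,v')\neq0$ with
\begin{equation}\label{E:rel}
dh(p)v+dh(q)v'=0\qquad\text{for all }h\in L .
\end{equation}
The same relation holds for every image of $(p,q,v,v')$ under $\Gamma$. We claim that there are images with $p_n\to p_\infty$ on wall 1 and $q_n\to q_\infty\neq p_\infty$.

By transitivity we can make $p_n$ converge to a point of wall 1, and we may assume that $q_n$ converges. If the limits coincide, we modify the sequence as follows. Fix $h\in L_0$ whose $I^2$ coefficient at wall 1 has a nonzero first Fourier coefficient. In a thin collar, the first Fourier coefficient of $h$ in $\vartheta$ is then nonzero for all $J>0$. Suppose that $p_n$ and $q_n$ have the same action. Their angles differ by some $\vartheta_0\notin2\pi\Z$, so $h_\vartheta(\vartheta,J)-h_\vartheta(\vartheta+\vartheta_0,J)$ is not identically zero in $\vartheta$. After rotating the pair with $\Phi_\psi$, an arbitrarily short flow along $X_h$ makes the actions differ. Once they differ, the twist of $\Phi_\psi$ makes the angles differ by $\pi$ while keeping both points near the wall. This proves the claim.

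At points tending to a wall, give a vector the weight $I^2|v_s|+I|v_I|$. At points tending to an interior point, use its length. Divide \eqref{E:rel} by the sum of the weights of $v_n$ and $v_n'$, and pass to a subsequence. A term whose base point tends to the point $s_0$ of wall $j$ converges to
\[
c_1b_j'(s_0)+2c_2b_j(s_0),
\]
with $b_j$ as in \eqref{E:L}. A term whose base point tends to an interior point converges to $dh(q_\infty)v_\infty'$. The limiting coefficients do not depend on $h$ and are not all zero.

If $q_\infty$ is on a wall, this contradicts Lemma~\ref{L:wall} with $m=2$ and $M=3$, because $q_\infty\ne p_\infty$. If $q_\infty$ is interior, take $h\in L_1$. The wall term vanishes, so $v'_\infty=0$ by Lemma~\ref{L:one}. The wall term then vanishes on all of $L$, which again contradicts Lemma~\ref{L:wall}.
\end{proof}

The next step is the classical argument that double transitivity implies irreducibility.

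\begin{lemma}\label{L:L2}
$L$ is $L^2$-dense in the functions of mean zero.
\end{lemma}

\begin{proof}
The orthogonal projection $\Pi$ onto the $L^2$ closure of $L$ commutes with $\Gamma$. Its Schwartz kernel on $A^\circ\times A^\circ$ is therefore annihilated by the fields $X_h\oplus X_h$ with $h\in L_0$. By Lemma~\ref{L:two} these fields span the tangent space off the diagonal. The complement of the diagonal is connected, so the kernel equals a constant $c$ there.

Put $Bg=\Pi g-c\int_Ag$. Then $\langle Bg,g'\rangle=0$ when $g$ and $g'$ are supported in disjoint compact subsets of $A^\circ$. By inner regularity the same holds for disjoint measurable sets. So $B$ commutes with multiplication by indicator functions, and $Bg=(B1)g$. Since $\Pi1=0$, the function $B1$ is constant. Thus $\Pi$ acts on functions of mean zero as a scalar. As $L\neq0$, that scalar is $1$.
\end{proof}

\paragraph*{From mean-square to smooth approximation.}
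We first use G\aa rding's smoothing by group averages.

\begin{lemma}\label{L:smooth}
Let $N$ be a union of closed collars of the two walls. If $g_n\in L$ converges to $g\in C^\infty(A)$ both in $L^2(A)$ and in $C^\infty(N)$, then $g\in L$.
\end{lemma}

\begin{proof}
Take thinner collars $N'$. Choose $h_1,\dots,h_m\in L_0$ whose fields span the tangent plane at every point of the closure of $A\setminus N'$. Let $\gamma_t=\Phi_{h_1}^{t_1}\circ\dots\circ\Phi_{h_m}^{t_m}$. For a mollifier $\rho_\eta$ on $\R^m$ of small radius $\eta$, put
\[
\mathcal M_\eta g=\int g\circ\gamma_t\,\rho_\eta(t)\,dt .
\]
This operator preserves $L$. For $p$ near the closure of $A\setminus N'$, the map $t\mapsto\gamma_t(p)$ is a submersion, so $\mathcal M_\eta$ has a smooth kernel there. On $N'$ it uses only values in $N$. Hence $\mathcal M_\eta g_n\to\mathcal M_\eta g$ in $C^\infty(A)$, and $\mathcal M_\eta g\in L$. Now let $\eta\to0$.
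\end{proof}

\begin{lemma}\label{L:local}
There is an open annulus $O\subset A^\circ$ such that $L$ contains every function of mean zero in $C_c^\infty(O)$.
\end{lemma}

\begin{proof}
We complexify $L$. Near wall 1 choose an open interval $\mathcal J$ of positive actions such that the closure of $\omega(\mathcal J)$ misses $\Z\cup\mu\Z$. Let $O=\{J\in\mathcal J\}$. Take $\Theta\in C_c^\infty(\R)$ equal to $1$ on $\omega(\mathcal J)$, with support missing $\Z\cup\mu\Z$. Choose collars $N$ of both walls, made of streamlines of $\psi$, so thin that $k\omega\notin\operatorname{supp}\Theta$ on $N$ for every $k\in\Z$. This is possible because $\omega$ stays away from zero there, so only finitely many $k$ matter.

Write $\Theta(\omega)=\int\check\Theta(t)e^{i\omega t}\,dt$, and put
\[
\mathcal Pg=\int\check\Theta(t)\,g\circ\Phi_\psi^t\,dt .
\]
This operator is bounded on $L^2(A)$. On $N$ and on $O$ it multiplies the $k$th Fourier mode by $\Theta(k\omega(J))$. In particular $\mathcal Pg=0$ on $N$. The derivatives of $\Phi_\psi^t$ grow polynomially on $N$, and $\check\Theta$ is a Schwartz function. So for $g\in L$ the function $\mathcal Pg$ is a limit, in $L^2(A)$ and in $C^\infty(N)$, of Riemann sums that lie in $L$.

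Let $g=\phi(J)e^{i\vartheta}$ with $\phi\in C_c^\infty(\mathcal J)$. By Lemma~\ref{L:L2} there are $g_n\in L$ converging to $g$ in $L^2$. Then $\mathcal Pg_n\to\mathcal Pg=g$ in $L^2$, and all these functions vanish on $N$. A diagonal choice of Riemann sums and Lemma~\ref{L:smooth} give $g\in L$.

Finally, for $\phi,\tilde\phi\in C_c^\infty(\mathcal J)$,
\[
\{\phi e^{ik\vartheta},\tilde\phi e^{i\vartheta}\}=\pm i\,(k\phi\tilde\phi'-\phi'\tilde\phi)\,e^{i(k+1)\vartheta}.
\]
Taking $\tilde\phi=1$ on $\operatorname{supp}\phi$ gives the amplitude $-\phi'$. Taking $\tilde\phi=J$ there gives $(k+1)\phi-(J\phi)'$. By induction and complex conjugation, $L$ contains $\phi e^{ik\vartheta}$ for all $\phi$ and all $k\neq0$. The case $k=-1$ gives every $\phi'(J)$. Summing Fourier series completes the proof.
\end{proof}

\paragraph*{Proof that $L=\cL$.}
Let $T$ be a continuous functional on $C^\infty(A)$ that annihilates $L$. By Lemma~\ref{L:local} and invariance, $T$ is a constant distribution on $\gamma O$ for each $\gamma\in\Gamma$. These sets cover $A^\circ$, so $T$ is constant there. After subtracting a multiple of $\int_A$, we may assume that $T$ is supported on the walls.

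Then $T(h)=\sum_j\sum_{m\le M}T_{j,m}(h_{j,m})$, where $h_{j,m}$ is the coefficient of $I^m$ at wall $j$ and the $T_{j,m}$ are distributions on the circle \cite[Theorem 2.3.5]{Hormander}. Descending induction on $m$ with Lemma~\ref{L:wall} shows that $T_{j,m}=0$ for $m\ge3$ and that $T_{j,2}$ is constant. So $T$ annihilates $\cL$. The Hahn--Banach theorem gives $\cL\subset L$. \qed

\paragraph*{Proof of Theorem~\ref{T:dense}.}
If $\gamma$ is the map of a path, then $\psi_j\circ\gamma-\psi_j\in L$. This follows by induction on the number of turns, from invariance and the identity
\[
\psi_j\circ\Phi_{\psi_i}^t-\psi_j=\int_0^t\{\psi_i,\psi_j\}\circ\Phi_{\psi_i}^\tau\,d\tau .
\]
Given a loop with turns $t_k$ of walls $j_k$, scale all its turns by $\tau\in[0,1]$. The resulting isotopy has Hamiltonian $\sum_kt_k\,\psi_{j_k}\circ\gamma_k$, where the $\gamma_k$ are maps of paths. Since the loop is closed, $\sum_kt_k\psi_{j_k}=0$. So this Hamiltonian lies in $L=\cL$, and $\cH_\delta\subset\cG$.

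Let $V$ be the span of the functions $\psi_j\circ\gamma-\psi_j$, where $\gamma$ is the map of a path in the open $\delta$-square. Mixed derivatives with respect to the turns of the path, taken at zero, give all iterated brackets. They are limits of finite differences, so $V$ is dense in $\cL$.

Follow such a path, turn wall $j$ by $t$, undo the turns of the path, and turn wall $j$ by $-t$. For small $|t|$ this is a loop in the square, with cycle map
\[
\Phi_{\psi_j}^{-t}\circ\gamma^{-1}\circ\Phi_{\psi_j}^t\circ\gamma .
\]
Its velocity at $t=0$ has Hamiltonian $\psi_j\circ\gamma-\psi_j$. Rescaling $t$ and concatenating loops gives a family $G_t$ for every $h\in V$. This family is generated by a smooth Hamiltonian $h_t$ with $h_0=h$.

Now $(G_{\tau/n})^n$ is the time-$\tau$ map of the Hamiltonian $h_{t\bmod\tau/n}$, which converges to $h$ in $C^\infty$, uniformly in $t$. So the closure of $\cH_\delta$ contains $\Phi_h^\tau$ for all $h\in V$, and hence for all $h\in\cL$. Approximating time-dependent Hamiltonians by piecewise constant ones shows that it contains $\cG$. \qed

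\subsection*{The Bernoulli map}

\paragraph*{Construction.}
The matrix $\Lambda=\left(\begin{smallmatrix}3&2\\2&1\end{smallmatrix}\right)$ acts on $\R^2/\Z^2$ and fixes the four half-integer points. In orthonormal eigencoordinates it is $(u_1,u_2)\mapsto(\lambda u_1,-u_2/\lambda)$, with $\lambda=2+\sqrt5$. Near each of the four points, centre these coordinates and write $\zeta=u_1+iu_2=re^{i\varphi}$.

Fix $r_1>0$ with $\lambda^3r_1<1/4$. At each point choose a nondecreasing function $\kappa(r)$, smooth and positive for $r>0$, with $\kappa=1$ for $r\ge r_1$. For small $r$ take
\[
\kappa=r\ \text{ at two of the points},\qquad \kappa=r^{2/3}\ \text{ at the other two}.
\]
Extend $\kappa$ by $1$ to the torus. On the discs $r<\lambda^2r_1$, define $F$ as the time-one map of
\[
Y=\kappa\log\lambda\,(u_1\partial_{u_1}-u_2\partial_{u_2}),
\]
followed by the reflection $u_2\mapsto-u_2$. This agrees with $\Lambda$ for $r\ge\lambda r_1$, and we put $F=\Lambda$ elsewhere. The field $Y$ is Hamiltonian for the area form $du_1\wedge du_2/\kappa$, with Hamiltonian proportional to $u_1u_2$. So $F$ preserves this area and reverses orientation.

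The map $F$ commutes with $-\id$, so it descends to the quotient sphere. Put $s=2\varphi$ near each of the four points.
\begin{itemize}
\item Where $\kappa=r$, replace the point by a boundary circle and use the chart $(s,r)$, $r\ge0$. The area element is $\frac12\,dr\,ds$, the Hamiltonian is proportional to $r^2\sin s$, and the reflection is $s\mapsto-s$.
\item Where $\kappa=r^{2/3}$, use the chart $w=r^{2/3}e^{is}$. The area element is a constant multiple of the Euclidean one, the Hamiltonian is proportional to $|w|^2\operatorname{Im}w$, and the reflection is $w\mapsto\bar w$. Call these two points $p_1$ and $p_2$.
\end{itemize}
Thus $F$ is a smooth diffeomorphism of a closed annulus, and it preserves a smooth positive area element.

Rescale the area so that the total is that of $A$. Identify the annulus with $A$ by a diffeomorphism that near each boundary circle has the form $(s,r)\mapsto(\pm s,I=\mathrm{const}\cdot r)$ and preserves area. Moser's theorem \cite{Moser} corrects it, away from the walls, to preserve area everywhere. Let $\sigma$ be the reflection of $A$ in the line of centres. Near the walls we now have $F=\sigma\circ\Phi_h^1$, where $h$ is a multiple of $I^2\sin s$ at each wall. Cutting off by functions of $I$, we may take $h\in\cL$.

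Set $f=F^2$. It fixes the walls pointwise, it fixes $p_1$ and $p_2$, and $Df(p_i)=\id$.

\begin{lemma}
$f\in\cG$.
\end{lemma}

\begin{proof}
Let $\mathcal D$ be the group of area-preserving diffeomorphisms that equal the identity near the walls. Both $\mathcal D$ and $\sigma$ preserve $\cL$, so they normalize $\cG$. Fix a collar of wall 1, and let $\mathcal S\subset\mathcal D$ be the group of shears $(s,I)\mapsto(s+k(I),I)$ supported in it. It contains a Dehn twist.

We claim that $\mathcal D\subset\mathcal S\cG$. The mapping class group of the annulus is generated by the Dehn twist \cite{FM}. So, after composition with a shear, any $g\in\mathcal D$ is joined to the identity by a compactly supported isotopy $g_t$. By Moser's theorem we may take $g_t\in\mathcal D$. Its Hamiltonian $H_t$ is constant near each wall, and we normalize it to vanish near wall 1.

Choose functions $e_1,e_2$ that depend only on $I$ in the collar and vanish near wall 1. Let $e_1=1$ and $e_2=0$ outside the collar and near its inner edge, and let $\int_Ae_2\ne0$. Then $H_t=h_t+\alpha_te_1+\alpha'_te_2$, where $h_t$ has compact support in $A^\circ$ and mean zero. The flow $k_t$ of $\alpha_te_1+\alpha_t'e_2$ lies in $\mathcal S$. The isotopy $k_t^{-1}g_t$ has Hamiltonian $h_t\circ k_t\in\cL$. This proves the claim.

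Since $\Phi_h^{-1}\sigma F\in\mathcal D$, we can write $F=\sigma k\gamma$ with $k\in\mathcal S$ and $\gamma\in\cG$. Now $\sigma k\sigma=k^{-1}$, so $(\sigma k)^2=\id$. Therefore $F^2=[(\sigma k)^{-1}\gamma(\sigma k)]\,\gamma\in\cG$.
\end{proof}

\paragraph*{An increasing quadratic form.}
On the connected open set $U=A^\circ\setminus\{p_1,p_2\}$ we have the flat norm $|v|$ inherited from the torus and the form
\[
Q=du_1^2-du_2^2=\operatorname{Re}(d\zeta^2).
\]
For a tangent vector $v=(v_1,v_2)$ carried by the flow of $Y$,
\[
\frac{dQ(v)}{dt}=2\log\lambda\Bigl[\kappa|v|^2+\frac{\kappa'(r)}{r}(u_1v_1+u_2v_2)^2\Bigr]\ge2\kappa|v|^2\log\lambda .
\]
During unit time, $r$, $\kappa$ and $|v|$ change by bounded factors, because $DY$ is bounded. The reflection preserves $Q$. Where $F=\Lambda$, the increase of $Q$ is $(\lambda^2-1)v_1^2+(1-\lambda^{-2})v_2^2$. Hence there are $c,C>0$ such that, for $p\in U$ and $v$ tangent at $p$,
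\begin{equation}\label{E:gain}
Q(Df\,v)-Q(v)\ge c\,\kappa(p)|v|^2,\qquad |Df\,v|\le C|v|,\qquad\kappa(f(p))\le C\kappa(p).
\end{equation}

Let $G$ be as in Theorem~\ref{T:model}. Put $g=G\circ f^{-1}$ and $\eta=\|g-\id\|_{C^3}$. We claim that, for small $\eta$,
\begin{equation}\label{E:pert}
|Q(Dg\,v)-Q(v)|\le C\eta\,\kappa(p)|v|^2\qquad(p\in U).
\end{equation}
This is clear on compact subsets of $U$. Near a wall or a point $p_i$, write $g$ as $\zeta\mapsto\tilde\zeta=\zeta e^{m}$ with $m$ small. Then $d\tilde\zeta=e^m(d\zeta+\zeta\,dm)$, so it is enough to show that
\begin{equation}\label{E:m}
|m|\le C\eta\kappa,\qquad|\zeta\,dm|\le C\eta\kappa\,|d\zeta| .
\end{equation}

Near a wall, $m=\log(\tilde r/r)+\frac i2(\tilde s-s)$. The map $g$ fixes the wall and preserves area, so $\partial\tilde r/\partial r=1$ at $r=0$. Thus $m$ is a smooth function of $(s,r)$ that vanishes at $r=0$, with $C^2$ norm at most $C\eta$. It follows that $|m|+|\partial_sm|\le C\eta r$ and $|\partial_rm|\le C\eta$. Since $|d\zeta|^2=dr^2+r^2ds^2/4$ and $\kappa=r$, this gives \eqref{E:m}.

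Near $p_i$, condition \eqref{E:jet} gives $|\tilde w-w|\le C\eta|w|^2$ and $|d\tilde w-dw|\le C\eta|w||dw|$. So $\ell=\log(\tilde w/w)$ satisfies $|\ell|\le C\eta|w|$ and $|d\ell|\le C\eta|dw|$. Here $m=\frac32\operatorname{Re}\ell+\frac i2\operatorname{Im}\ell$, $|dw|\le2|w||d\zeta|/|\zeta|$ and $\kappa=|w|$. This again gives \eqref{E:m}.

Combining \eqref{E:gain} and \eqref{E:pert}, for small $\eta$ we obtain
\begin{equation}\label{E:final}
Q(DG\,v)-Q(v)\ge\tfrac12c\,\kappa(p)|v|^2\qquad(p\in U).
\end{equation}

\paragraph*{Proof of Theorem~\ref{T:model}.}
Inequality \eqref{E:final} makes $Q$ an infinitesimal Lyapunov function in the sense of Katok and Burns \cite{KB}. We give their ergodicity argument in the present setting.

By \eqref{E:final}, nonzero vectors with $Q\ge0$ are mapped to vectors with $Q>0$. Wojtkowski's theorem \cite{Woj} states that an area-preserving surface diffeomorphism with a strictly invariant cone field has nonzero Lyapunov exponents almost everywhere. For such a map, Pesin theory \cite{Pesin,BP} provides three facts:
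\begin{enumerate}
\item[(i)] almost every point has stable and unstable curves, whose local pieces have uniform size on compact sets of nearly full area;
\item[(ii)] both families of curves are absolutely continuous;
\item[(iii)] if every power of the map is ergodic, the map is Bernoulli.
\end{enumerate}

Almost every $p$ returns infinitely often, in both directions of time, to a compact set $K\subset U$ as in (i). Its unstable curve therefore lies in the invariant set $U$. Suppose that a nonzero vector $v$ tangent to this curve had $Q(v)\le0$. Then $Q(DG^{-n}v)\le Q(DG^{-1}v)<0$ for all $n\ge1$, whereas $|DG^{-n}v|\to0$ along the return times. So $Q>0$ along unstable curves. Each of them is the image of another. By \eqref{E:final}, their slopes $|du_2/du_1|$ are then bounded by a constant less than $1$ on compact subsets of $U$.

Measure unstable arcs by $\int\sqrt Q$. By \eqref{E:final} this length never decreases under $G$. It increases by a fixed amount whenever the arc contains half of a local unstable curve of a point of $K$. Pulling back to the return times shows that each half of the unstable curve through $p$ has infinite length. Inside a coordinate box that half is a graph of slope less than $1$, so it must leave the box. The same conclusions hold for stable curves, with $u_1$ and $u_2$ exchanged.

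Consequently each point of $U$ has a neighbourhood in which, for almost every pair $p,q$, the unstable curve of $p$ meets the stable curve of $q$ transversally. Forward Birkhoff averages of a continuous function are constant on stable curves, backward averages are constant on unstable curves, and the two agree almost everywhere. By (ii), Hopf's argument shows that they are almost everywhere constant on the neighbourhood. The set $U$ is connected and has full area, so $G$ is ergodic. Inequality \eqref{E:final} also holds for every positive power of $G$, so every power is ergodic. By (iii), $G$ is Bernoulli. \qed

\begin{thebibliography}{99}
\bibitem{SW} Shapere A, Wilczek F. Geometry of self-propulsion at low Reynolds number. J Fluid Mech 198 (1989) 557.
\bibitem{Arrieta} Arrieta J, Cartwright JHE, Gouillart E, Piro N, Piro O, Tuval I. Geometric mixing, peristalsis, and the geometric phase of the stomach. PLoS ONE 10(7) (2015); arXiv:1206.6894.
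\bibitem{Frontiers} Aref H, et al. Frontiers of chaotic advection. Rev Mod Phys 89 (2017) 025007.
\bibitem{AB} Aref H, Balachandar S. Chaotic advection in a Stokes flow. Phys Fluids 29 (1986) 3515.
\bibitem{Chaiken} Chaiken J, Chevray R, Tabor M, Tan QM. Experimental study of Lagrangian turbulence in a Stokes flow. Proc R Soc Lond A 408 (1986) 165.
\bibitem{KW} Kaper TJ, Wiggins S. An analytical study of transport in Stokes flows exhibiting large-scale chaos in the eccentric journal bearing. J Fluid Mech 253 (1993) 211.
\bibitem{BAS} Boyland PL, Aref H, Stremler MA. Topological fluid mechanics of stirring. J Fluid Mech 403 (2000) 277.
\bibitem{SOW} Sturman R, Ottino JM, Wiggins S. The Mathematical Foundations of Mixing. Cambridge University Press, 2006.
\bibitem{ELM} Elgindi TM, Liss K, Mattingly JC. Optimal enhanced dissipation and mixing for a time-periodic, Lipschitz velocity field on $\mathbb T^2$. Duke Math J 174 (2025).
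\bibitem{BCZG} Blumenthal A, Coti Zelati M, Gvalani RS. Exponential mixing for random dynamical systems and an example of Pierrehumbert. Ann Probab 51 (2023) 1559.
\bibitem{GH} Glass O, Horsin T. Lagrangian controllability at low Reynolds number. ESAIM Control Optim Calc Var 22 (2016) 1040.
\bibitem{BT} Berger P, Turaev D. Generators of groups of Hamiltonian maps. Israel J Math (2025).
\bibitem{AK} Agrachev A, Kazandjian B. Approximate controllability on the group of volume-preserving diffeomorphisms. arXiv:2601.16939 (2026).
\bibitem{Hu} Hu W. Approximate mixing controllability by switching between two incompressible flows on general domains. arXiv:2612.19527 (2026).
\bibitem{Katok} Katok A. Bernoulli diffeomorphisms on surfaces. Ann of Math 110 (1979) 529.
\bibitem{GK} Gerber M, Katok A. Smooth models of Thurston's pseudo-Anosov maps. Ann Sci \'Ec Norm Sup\'er 15 (1982) 173.
\bibitem{Gerber} Gerber M. Conditional stability and real analytic pseudo-Anosov maps. Mem Amer Math Soc 54, no.\ 321 (1985).
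\bibitem{LL} Lewowicz J, Lima de S\'a E. Analytic models of pseudo-Anosov maps. Ergodic Theory Dynam Systems 6 (1986) 385.
\bibitem{Gouillart} Gouillart E, et al. Walls inhibit chaotic mixing. Phys Rev Lett 99 (2007) 114501.
\bibitem{BR} Ballal BY, Rivlin RS. Flow of a Newtonian fluid between eccentric rotating cylinders: inertial effects. Arch Rational Mech Anal 62 (1976) 237.
\bibitem{Hormander} H\"ormander L. The Analysis of Linear Partial Differential Operators I. Springer, 1983.
\bibitem{Moser} Moser J. On the volume elements on a manifold. Trans Amer Math Soc 120 (1965) 286.
\bibitem{FM} Farb B, Margalit D. A Primer on Mapping Class Groups. Princeton University Press, 2012.
\bibitem{KB} Katok A, Burns K. Infinitesimal Lyapunov functions, invariant cone families and stochastic properties of smooth dynamical systems. Ergodic Theory Dynam Systems 14 (1994) 757.
\bibitem{Woj} Wojtkowski M. Invariant families of cones and Lyapunov exponents. Ergodic Theory Dynam Systems 5 (1985) 145.
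\bibitem{Pesin} Pesin YB. Characteristic Lyapunov exponents and smooth ergodic theory. Russian Math Surveys 32(4) (1977) 55.
\bibitem{BP} Barreira L, Pesin Y. Nonuniform Hyperbolicity. Cambridge University Press, 2007.
\end{thebibliography}

\end{document}
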